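\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\perf}{\mathit{perf}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{\textbf{Calabi-Yau completions via hyperplane sections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be the Milnor fiber of an isolated hypersurface singularity of dimension $n\geq3$. Over a field of characteristic different from $2,3,5$, we prove that the wrapped Fukaya category of $M$ is the $n$-Calabi-Yau completion of the directed algebra of vanishing cycles if and only if the singularity is compound Du Val. This is also exactly when the Fukaya algebra of vanishing cycles is a cyclic completion, and exactly when $M$ admits a quasi-dilation. In characteristic $2$ the two descriptions by completions, compatibly with vanishing cycles, hold if and only if the singularity is a double suspension.
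\end{abstract}

\section{Introduction}

\subsection{Background}

Let $h:(\C^{n+1},0)\rightarrow(\C,0)$ have an isolated critical point, and fix a coefficient field $\K$. The completed Milnor fiber $M_h$ is a Weinstein $2n$-manifold with trivial canonical bundle. A distinguished basis of vanishing cycles $V_1,\dots,V_\mu$ gives two $\mathbb{Z}$-graded $A_\infty$-algebras over $\Bbbk=\bigoplus_i\K e_i$,
\[
\V_h=\bigoplus_{i,j}\mathit{CF}^\ast(V_i,V_j)\quad\supset\quad\A_h=\Bbbk\oplus\bigoplus_{i<j}\mathit{CF}^\ast(V_i,V_j).
\]
The directed algebra $\A_h$ generates the Fukaya-Seidel category of $h$. It is often computable, and it does not change when squares of new variables are added to $h$. The wrapped Fukaya category $\W(M_h)$ is much less accessible.

A directed algebra $\A$ can be made Calabi-Yau in two universal ways, by Segal's \textit{cyclic completion} \cite{seg} and by Keller's \textit{Calabi-Yau completion} \cite{ke}:
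\[
\B_n(\A)=\A\oplus\A^\vee[-n],\qquad\Pi_n(\A)=T_\A(\A^![n-1]).
\]
Here $\A^\vee$ is the linear dual of $\A$, and $\A^!$ is the inverse dualizing bimodule. One may ask for which $h$ these constructions recover $\V_h$ and $\W(M_h)$.

Seidel \cite{se2} proved that $\V_h\cong\B_n(\A_h)$ when $h$ is a double suspension and $\mathrm{char}(\K)\neq2$. The corresponding description of $\W(M_h)$ is known for simple singularities \cite{etl,ekl,lu2}; see \cite{kl} for general plumbings. Li \cite{li1} obtained it for the threefolds $M_{p,q,r}$ defined by
\begin{equation}\label{eq:pqr}
x^p+y^q+z^r+\lambda xyz+w^2
\end{equation}
by computing a Chekanov-Eliashberg algebra. He later treated double suspensions of Brieskorn-Pham polynomials in characteristic zero \cite{li3}. Lekili and Ueda \cite[Section 3]{lu2} expected the same for double suspensions of invertible polynomials. For invertible polynomials, mirror symmetry gives another approach to $\W(M_h)$ \cite{lu1,gam,evl}. In the negative direction, \cite{lu1} contains non-formal examples of $\V_h$, and Seidel \cite{se3} ruled out dilations for smooth affine hypersurfaces of degree at least three that are transverse to the hyperplane at infinity.

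\paragraph{Conventions} Wrapped Fukaya categories are triangulated and split-closed. Algebras are strictly unital, and we pass freely between dg and $A_\infty$ models. Modules are right modules unless stated otherwise, and tensor products and $\hom$'s are derived. A module is \textit{finite} if its total cohomology is finite-dimensional.

\subsection{Main result}

We say that $h$ \textit{has a section of type} $\Gamma$ if, in some holomorphic coordinates, its restriction to a linear subspace $\C^3$ is a simple singularity with Dynkin diagram $\Gamma$. If such a section exists, $h$ is \textit{compound Du Val}. The \textit{bad} primes are $2$ for $D_m$; $2,3$ for $E_6$ and $E_7$; and $2,3,5$ for $E_8$. Type $A_m$ has none.

\begin{theorem}\label{theorem:main}
Let $n\geq3$ and $\mathrm{char}(\K)\neq2,3,5$. The following are equivalent.
\begin{itemize}
\item[(a)] $h$ is compound Du Val.
\item[(b)] $\V_h\cong\B_n(\A_h)$ as $A_\infty$-algebras over $\Bbbk$.
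\item[(c)] There is an equivalence $\W(M_h)\cong\Pi_n(\A_h)^\perf$ sending $V_i$ to the module $e_i\A_h$.
\item[(d)] $\W(M_h)$ is Morita equivalent to $\Pi_n(\mathcal{C})$ for some homologically smooth dg algebra $\mathcal{C}$.
\item[(e)] $M_h$ admits a quasi-dilation.
\end{itemize}
\end{theorem}

In (c), $\Pi_n(\A_h)$ acts on $e_i\A_h$ through its projection to $\A_h$. Theorem \ref{theorem:main} follows at once from the first two parts of the next statement, which also treats small characteristics.

\begin{theorem}\label{theorem:char}
Let $n\geq3$, and let $\K$ be any field.
\begin{itemize}
\item[(i)] If $h$ has a section of a type for which $\mathrm{char}(\K)$ is not bad, then (b)--(e) hold, for every distinguished basis.
\item[(ii)] Each of (b)--(e), for any one distinguished basis, implies (a).
\item[(iii)] If $\mathrm{char}(\K)=2$, each of (b) and (c) holds if and only if the Hessian of $h$ at $0$ has rank at least $2$.
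\end{itemize}
\end{theorem}

In characteristic $3$ this leaves undecided the compound Du Val singularities with only sections of type $E$, and in characteristic $5$ those with only sections of type $E_8$. The proof starts from the following result, which is not restricted to germs.

\begin{theorem}\label{theorem:double}
Let $\K$ be any field, and let $\pi:E\rightarrow\C$ be an exact Lefschetz fibration with $c_1(E)=0$, Weinstein fiber of dimension $2d\geq2$, and directed algebra $\A$. Assume that $\W(E)=0$. Then the fiber $M^{\sigma\sigma}$ of $\pi+u_1^2+u_2^2$ satisfies
\[
\W(M^{\sigma\sigma})\cong\Pi_{d+2}(\A)^\perf,
\]
and its vanishing cycles correspond to the modules $e_i\A$.
\end{theorem}

The hypothesis holds for the Morsification of any germ, whose total space is a ball. So the expectation of \cite{lu2} is correct, with no need for invertibility.

Let us compare with \cite{li1}. If one of $p,q,r$ is $2$, then $M_{p,q,r}$ comes from a double suspension and Theorem \ref{theorem:double} applies. This includes the generalized Milnor fibers considered there. If $p,q,r\geq3$, then (\ref{eq:pqr}) has a section of type $D_4$, and Theorem \ref{theorem:char}(i) applies when $\mathrm{char}(\K)\neq2$.

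\paragraph{Remark} The results of \cite{li1} are stated over any field. For $p,q,r\geq3$ the Hessian of (\ref{eq:pqr}) has rank one. In characteristic $2$, Theorem \ref{theorem:char}(iii) therefore contradicts \cite[Corollary 1.1]{li1}, and with it the description of $\W(M_{p,q,r})$ from which that corollary is deduced. We have not located the discrepancy in the Legendrian computation. Our obstruction is explicit (Section \ref{section:two}), and for the $D_4$ surface it agrees with the exceptional behavior in characteristic $2$ found in \cite{etl}.
\bigskip

The positive direction is an induction on hyperplane sections, carried out for all the stabilizations $h+u_1^2+\dots+u_{2k}^2$ at once. Their wrapped Fukaya categories turn out to be regradings of one bigraded category, which Theorem \ref{theorem:double} identifies by letting $k\rightarrow\infty$. The induction is a categorical counterpart of the way Seidel and Solomon \cite{ss} propagate dilations through Lefschetz fibrations. Treating the Calabi-Yau dimension as a second grading is familiar from \cite{ss,iq}. The negative direction extends an argument of Seidel \cite[Example 2.7]{se3} for cubics, used for quasi-dilations in \cite{li2}.

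\subsection{Applications}

By Reid \cite{re}, an isolated threefold hypersurface singularity is terminal if and only if it is compound Du Val.

\begin{corollary}
Let $n=3$ and $\mathrm{char}(\K)=0$. Then $\W(M_h)$ is a $3$-Calabi-Yau completion if and only if $h^{-1}(0)$ is terminal.
\end{corollary}

Combining (c) with Lemma \ref{lemma:Koszul} below and the closed-open isomorphism \cite{ga1,cdgg} gives the following.

\begin{corollary}
Under the assumption of Theorem \ref{theorem:char}(i), $\W(M_h)$ has a split-generator whose endomorphism algebra is Koszul dual to $\V_h$ in the bigraded sense, and
\[
\mathit{SH}^\ast(M_h)\cong\mathit{HH}^\ast(\Pi_n(\A_h)).
\]
\end{corollary}

We do not address singly graded Koszul duality, which requires an additional finiteness statement.

\section{Algebraic preliminaries}

\subsection{Weights}

A \textit{weighted} complex has a second grading $C=\bigoplus_{w\in\mathbb{Z}}C_w$ preserved by the differential. Weighted algebras, modules and categories are defined similarly, with all operations preserving weights. Morphism complexes contain morphisms of every weight. For $k\in\mathbb{Z}$ put
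\[
R_kC=\bigoplus_wC_w[2kw].
\]
Thus $R_0$ forgets the weights. The shifts are even, so no signs intervene. The operation $R_k$ commutes with taking directed subalgebras and cones of homogeneous morphisms, hence with mutations and twist functors. It also commutes with dg quotients, whose morphism complexes are direct sums of tensor products.

\begin{lemma}\label{lemma:Morita}
Let $\Phi$ be a weighted functor from $\Q$ to the weighted perfect modules over a weighted dg algebra $\Pi$. If $R_k\Phi:R_k\Q\rightarrow(R_k\Pi)^\perf$ is a Morita equivalence for one $k$, then it is so for all $k$.
\end{lemma}
\begin{proof}
Full faithfulness is checked weight by weight, so it does not depend on $k$. Suppose $Y$ is a weighted module with $\hom(\Phi X,Y)\simeq0$ for all $X$. Since $\Phi X$ is perfect, $R_kY$ is right orthogonal to all $R_k\Phi X$, so $Y\simeq0$. Hence the compact objects $\Phi X$ and their weight shifts split-generate the weighted module $\Pi$. This persists after any regrading.
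\end{proof}

\subsection{Koszul duality}

Let $\A$ be a finite-dimensional directed algebra over $\Bbbk$. It is homologically smooth, its finite modules are perfect, and $\A^\vee$ and $\A^!$ are mutually inverse bimodules. Write $\theta=\A^![n-1]$, $\Pi=\Pi_n(\A)$ and $\B=\B_n(\A)$. Give $\theta\subset\Pi$ weight $1$, and give $\A^\vee[-n]\subset\B$ weight $-1$. Then
\[
R_k\Pi=\Pi_{n+2k}(\A),\qquad R_k\B=\B_{n+2k}(\A).
\]
Note that any weighted $A_\infty$-algebra concentrated in weights $0$ and $-1$ is the trivial extension of its weight $0$ part by its weight $-1$ part. The following is a standard form of Koszul duality.

\begin{lemma}\label{lemma:Koszul}
\begin{itemize}
\item[(i)] $\hom_\Pi(\A,\A)\cong\B$ as weighted algebras over $\Bbbk$.
\item[(ii)] $G=\hom_\Pi(-,\A)$ is an anti-equivalence from weighted perfect $\Pi$-modules to finite weighted left $\B$-modules.
\item[(iii)] For fixed $\A$ and large $n$, the same holds without weights.
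\end{itemize}
\end{lemma}
\begin{proof}
The resolution $\theta\otimes_\A\Pi\rightarrow\Pi$ of $\A$ shows that $\hom_\Pi(\A,\A)$ consists of $\A$ in weight $0$ and $\theta^{-1}[-1]=\A^\vee[-n]$ in weight $-1$. This proves (i).

The map $\hom(\Pi,Y)\rightarrow\hom(GY,G\Pi)$ is a quasi-isomorphism for $Y=\A$ by the Yoneda lemma, and hence for $Y=\Pi/\Pi_{\geq j}$. For $Y=\Pi_{\geq j}=\theta^{\otimes j}\otimes_\A\Pi$, both sides vanish in weights less than $j$. Indeed, $GY$ has weight $-j$, $G\Pi=\A$ has weight $0$, and $\B$ has non-positive weights. Letting $j\rightarrow\infty$ shows that $G$ is fully faithful. The weight filtration shows that shifts of $G\Pi=\A$ split-generate all finite weighted modules. This proves (ii).

Without weights, $\hom_\B(\A,\A)$ is $\prod_j\theta^{\otimes j}$ instead of $\bigoplus_j\theta^{\otimes j}$. Taking finite-dimensional cofibrant models, $\theta^{\otimes j}$ lies in degrees at most $j(C-n)$, with $C$ depending only on $\A$. So the sum and the product agree for large $n$. Finally, shift the objects so that the radical of a minimal model of $\A$ lies in positive degrees. For large $n$ the same holds for $\B$. The degree filtration of a finite minimal $\B$-module then has semisimple subquotients, and these are split-generated by $\A$.
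\end{proof}

\section{Suspending Lefschetz fibrations}

\subsection{From the fiber to the total space}

Let $E\rightarrow\C$ be an exact Lefschetz fibration with $c_1(E)=0$ and Weinstein fiber $F$ of dimension $2d\geq0$. Choose vanishing paths $\gamma_1,\dots,\gamma_m$, with thimbles $\Delta_i$. Give the vanishing cycles $U_i$ the brane structures induced from the thimbles. Let $\U$ be their Fukaya algebra and $\D\subset\U$ its directed subalgebra.

The next statement is a form of the localization theorem of Abouzaid and Seidel \cite{as}, together with results of \cite[Section 18]{se1}. We deduce it from \cite{gps}, so that it holds in every characteristic.

\begin{proposition}\label{proposition:Lefschetz}
\begin{itemize}
\item[(i)] The partially wrapped category $\W(E,F)$ is equivalent to $\D^\perf$, with $\Delta_i\mapsto e_i\D$. Hurwitz moves act on thimbles by mutations.
\item[(ii)] $\W(E)$ is the split-closure of $\D^\perf/\mathcal{K}$, where $\mathcal{K}$ is the thick subcategory generated by the $\D$-module $\U$. Every finite $\U$-module lies in $\mathcal{K}$. Closed exact Lagrangian branes are left and right orthogonal to $\mathcal{K}$.
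\item[(iii)] Let $i<j$, and suppose that $\gamma_i\cup\gamma_j$ is a matching path. Up to shifts, its matching cycle is the cone of a morphism $\Delta_i\rightarrow\Delta_j$ given by an invertible element of $\mathit{HF}^\ast(U_i,U_j)$.
\end{itemize}
\end{proposition}
\begin{proof}
We use two results from \cite[Section 1]{gps}. First, the thimbles of any distinguished basis form a full exceptional collection in $\W(E,F)$. Second, $\W(E)$ is the quotient of $\W(E,F)$ by the objects $\cup L$. Here $L$ runs over the objects of $\W(F)$, and $\cup L$ is the product of $L$ with a small arc around the stop.

Fix $L$. Wrap the thimbles so that their projections and one leg of this arc cross at a single point and nowhere else. Further wrapping creates no new intersections. So the morphisms from $\Delta_i$ to $\Delta_j$ for $i<j$, and from $\Delta_i$ to $\cup L$, are computed in this position. By the open mapping theorem, the relevant polygons lie in the fiber over the crossing point. Thus the thimbles have endomorphism algebra $\D$, and $\cup L$ becomes the finite $\U$-module $\bigoplus_i\mathit{CF}^\ast(U_i,L)$, restricted to $\D$. A member of a full exceptional collection is determined up to shift by the others, which gives the claim about Hurwitz moves.

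Taking $L=U_j$ shows that $\U$ lies in the kernel of the quotient. Conversely, a finite $\U$-module $Z$ is, over $\D$, a retract of $Z\otimes_\D\U$. The latter lies in $\mathcal{K}$ because $Z$ is perfect over $\D$. Since $\cup L$ can be pushed to infinity, it is orthogonal to closed Lagrangians on both sides. This proves (ii).

For (iii), the multiplicity of $\Delta_l$ in the minimal twisted complex of an object is the dimension of its Floer cohomology with the $l$-th dual thimble. The matching cycle meets the $i$-th and $j$-th dual thimbles once each and misses the others. So it is the cone of some $u\in\mathit{HF}^\ast(U_i,U_j)\cong H^\ast(S^d)$. Its orthogonality to $\cup U_i$ says that composition with $u$ is an isomorphism, so $u$ is invertible.
\end{proof}

\subsection{Adding a power of a new variable}

Now let $\pi:E\rightarrow\C$ have fiber $F$ and vanishing cycles $V_1,\dots,V_\mu$, with algebras $\A\subset\V$. Let $t:\J\rightarrow\A$ be the homotopy fiber of the bimodule map $\A\rightarrow\V$. By \cite[Proposition 5.1]{se2},
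\begin{equation}\label{eq:duality}
\V/\A\cong\A^\vee[-d],\qquad\J\cong\A^\vee[-d-1].
\end{equation}

Let $N\in\{2,3\}$. The fiber of $\pi+z^N$ is the total space of a Lefschetz fibration with fiber $F$, whose list of vanishing cycles is $(V_1,\dots,V_\mu)$ repeated $N$ times. The matching cycles $V_{i,a}$ joining the $a$-th and $(a+1)$-st copies of $V_i$, in a lexicographic order, form a distinguished basis for $\pi+z^N$. See \cite[Section 6]{se2} for $N=2$. We need $N=3$ only for Brieskorn-Pham polynomials, for which see \cite{fu}.

Let $\mathcal{T}$ be the path algebra of $1\rightarrow\dots\rightarrow N$, let $\mathcal{S}=\K^N$ be its semisimple quotient, and let $C=\bigoplus_{a<N}\mathit{Cone}(a\rightarrow a+1)$. Put
\[
\A_N=\hom_\mathcal{T}(C,C),\qquad\V_N=\hom_\mathcal{S}(C,C).
\]
Let $t_N:\J_N\rightarrow\A_N$ be the fiber of the natural surjection $\A_N\rightarrow\V_N$ of dg algebras. For $N=2$, this map is the diagonal $\K\rightarrow\K\times\K$ on cohomology. For $N=3$, after shifting a summand of $C$, it embeds the path algebra of one arrow $\alpha$ in $\K\times\mathrm{Mat}_2(\K)\times\K$, with $\alpha$ going to an off-diagonal matrix unit. In both cases $\J_N\cong\A_N^\vee[-1]$, and $(\A_N,\V_N)$ is the pair associated to the function $z^N$. In particular (\ref{eq:duality}) holds for $z^3$, the only case with $d=0$ that we use.

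\begin{lemma}\label{lemma:TS}
If $d=0$, assume that $\K=\mathbb{F}_2$. The Fukaya algebra $\V'$ of the $V_{i,a}$ is the fiber product of
\[
\V\otimes\A_N\longrightarrow\V\otimes\V_N\longleftarrow\A\otimes\V_N.
\]
The associated data are $\A'\cong\A\otimes\A_N$, $\J'\cong\J\otimes\J_N$ and $t'=t\otimes t_N$.
\end{lemma}
\begin{proof}
The directed algebra of the repeated list is the fiber product of $\V\otimes\mathcal{T}\rightarrow\V\otimes\mathcal{S}\leftarrow\A\otimes\mathcal{S}$. Under our assumption, every homogeneous invertible element of $H^\ast(S^d)$ is a scalar. So by Proposition \ref{proposition:Lefschetz}(iii), $V_{i,a}$ is the cone of $e_i$ between consecutive copies of the $i$-th thimble. Taking endomorphisms of these cones gives the formula for $\V'$.

The fiber of the natural map $\A\otimes\A_N\rightarrow\V'$ is the total fiber $\J\otimes\J_N$ of the resulting square, mapping by $t\otimes t_N$. This is a shift of $(\A\otimes\A_N)^\vee$, so it has no components from an earlier object to a later one. Hence $\A\otimes\A_N$ is the directed subalgebra.
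\end{proof}

For $N=2$ this is Seidel's algebraic suspension \cite{se2}. The algebra $\V^\sigma=\A\times^h_\V\A$ consists of triples $(a_1,a_2,v)\in\A\oplus\A\oplus\V[-1]$, with product
\[
(a_1,a_2,v)(a_1',a_2',v')=(a_1a_1',\ a_2a_2',\ a_2v'\pm va_1').
\]
Its directed subalgebra is the diagonal copy of $\A$. Let $p_1,p_2:\V^\sigma\rightarrow\A$ be the projections. We record two facts.
\begin{itemize}
\item[(S1)] $\V^\sigma=\A\oplus\ker p_2$, and $\ker p_2\cong\J$ as $\A$-bimodules, with $p_1$ restricting to $t$. The right action of $\V^\sigma$ on $\ker p_2$ factors through $p_1$. In particular, the product $\J\otimes_\A\J\rightarrow\J$ is $1\otimes t$.
\item[(S2)] $p_1^\ast\V\cong p_2^\ast\V$ as right $\V^\sigma$-modules, since both are quasi-isomorphic to $\V\times^h_\V\V$.
\end{itemize}

\subsection{Double suspensions}

\begin{proof}[Proof of Theorem \ref{theorem:double}]
The manifold $M^{\sigma\sigma}$ is the total space of a Lefschetz fibration whose list of vanishing cycles is two copies of the basis for $\pi+u_1^2$. A module over its directed algebra $\D$ consists of $\A$-modules $X_1,X_2$ and a map $X_2\otimes_\A\V^\sigma\rightarrow X_1$. By (S1), this map has two components,
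\[
f:X_2\rightarrow X_1,\qquad g:X_2\otimes_\A\J\rightarrow X_1.
\]
A $\V^\sigma$-module $Z$ gives a $\D$-module $\iota Z$ with $X_1=X_2=Z$. By Proposition \ref{proposition:Lefschetz}(ii), $\mathcal{K}$ is generated by $\iota\V^\sigma$ and contains $\iota Z$ for every finite $Z$.

We claim that $\mathcal{K}$ is also generated by
\[
P:=\iota(p_2^\ast\A)=(X_1=X_2=\A,\ f=\id,\ g=0).
\]
Since $\W(E)=0$, Proposition \ref{proposition:Lefschetz}(ii) shows that $\V$ split-generates $\A^\perf$. By (S2), the modules $p_1^\ast\A$ and $p_2^\ast\A$ therefore generate the same thick subcategory. By (S1), $\V^\sigma$ is an extension of $p_2^\ast\A$ by $p_1^\ast\J$, so it lies in that subcategory. The claim follows.

Now $P$ is the quotient of the projective module $(X_1,X_2)=(\V^\sigma,\A)$ by $(\J,0)$. So $\hom_\D(P,X)$ is the fiber of the adjoint $X_2\rightarrow\hom_\A(\J,X_1)$ of $g$. The bimodule $\J$ is invertible, with inverse $\theta=\A^![d+1]$. Setting $Y=X_1\otimes_\A\theta$, we can rewrite a $\D$-module as a pair of maps
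\[
g:X_2\rightarrow Y,\qquad f:X_2\otimes_\A\theta\rightarrow Y.
\]
It is right orthogonal to $\mathcal{K}$ exactly when $g$ is a quasi-isomorphism.

These objects form the derived category of $T_\A(\theta)=\Pi_{d+2}(\A)$. Indeed, send a $T_\A(\theta)$-module $X$ to $X_2=Y=X$, with $g=\id$ and $f$ the action. Every object with $g$ a quasi-isomorphism arises in this way. Morphism complexes on both sides are the fiber of
\[
\hom_\A(X,X')\rightarrow\hom_\A(X\otimes_\A\theta,X').
\]
The right orthogonal of $\mathcal{K}$ is the derived category of $\D^\perf/\mathcal{K}$, so passing to compact objects gives the equivalence.

Finally, the $i$-th vanishing cycle is the cone of $e_i$. It has $X_1=e_i\J$, $X_2=e_i\A$, $f=0$ and $g=\id$. This is the module $e_i\A$.
\end{proof}

By Lemma \ref{lemma:Koszul}(i), the Fukaya algebra of vanishing cycles in $M^{\sigma\sigma}$ is then $\B_{d+2}(\A)$. This recovers \cite[Corollary 6.5]{se2} in our setting, in every characteristic. The same lemma shows that (c) always implies (b).

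\section{Hyperplane sections}

\subsection{The Lefschetz fibration on a Milnor fiber}

We first note that $M_h$ can be cut out by any ellipsoid $\{\sum\kappa_i|x_i|^2\leq1\}$ contained in a fixed small ball. It suffices to see that all such ellipsoids are transverse to $h^{-1}(0)$. Otherwise, the curve selection lemma gives an analytic arc $x(s)$ with $x(0)=0$ and $x(s)\neq0$ for $s>0$, and coefficients $\kappa_i(s)>0$, such that $\sum\kappa_i(s)\frac{d}{ds}|x_i(s)|^2=0$. This is impossible: for small $s>0$ every term is non-negative and one is positive.

Write $h=h(x,z)$ with $x\in\C^n$ and $n\geq3$. Assume that $h'=h(\cdot,0)$ has an isolated critical point. For $k\geq0$ put
\[
h_k=h+u_1^2+\dots+u_{2k}^2,\qquad h_k'=h'+u_1^2+\dots+u_{2k}^2.
\]
Fix distinguished bases for $h$ and $h'$. The same vanishing paths define distinguished bases for all $h_k$ and $h_k'$.

\begin{lemma}\label{lemma:bifibration}
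$M_{h_k}$ is the total space of a Lefschetz fibration with fiber $M_{h_k'}$ and vanishing cycles $U_1,\dots,U_m$, with the following properties.
\begin{itemize}
\item[(i)] Each $U_l$ is obtained from a member of the basis for $h_k'$ by applying a word in the Dehn twists along that basis.
\item[(ii)] The members of the basis for $h_k$ are matching cycles.
\end{itemize}
The number $m$, the words in (i) and the matching paths in (ii) do not depend on $k$.
\end{lemma}
\begin{proof}
Morsify $h$ by a small generic linear function $\xi\cdot x+\zeta z$, and work in an ellipsoid that is thin in the $z$-direction. On a generic fiber, $z$ is a Lefschetz fibration with fiber $M_{h'}$. As the fiber moves along a vanishing path, two critical values of $z$ collide. The vanishing cycle is the matching cycle of the path obtained by following this collision backwards \cite[Lemma 16.15]{se1}. After stabilization all critical points have $u=0$. So the critical values and their motion do not depend on $k$. This gives (ii).

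The hypersurfaces $\{h(\cdot,z)+\xi\cdot x=c\}$ form an unfolding of $h'$ with parameters $(z,\xi,c)$. Its discriminant is unchanged by stabilization and is finite over the $(z,\xi)$-space. It is irreducible, being the image of the $(x,z)$-space. The fundamental group of its complement is therefore generated by loops in a generic $c$-line. These loops act by Dehn twists along a distinguished basis for $h_k'$. Moreover, every vanishing path is homotopic to a loop followed by one of the distinguished paths. Any two distinguished bases differ by Hurwitz moves, which can be chosen independently of $k$. This gives (i).
\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{proposition:induction}
If (b) holds for $h'$ and one distinguished basis, then (b) and (c) hold for $h$ and every distinguished basis.
\end{proposition}
\begin{proof}
\textit{Step 1: a weighted model.} We have
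\[
\V_{h_k'}\cong R_k\B_{n-1}(\A_{h'})\qquad\text{for all }k\geq0,
\]
by assumption for $k=0$, and by Theorem \ref{theorem:double} and Lemma \ref{lemma:TS} for $k>0$. Dehn twists act by twist functors \cite[Corollary 17.17]{se1}. So Lemma \ref{lemma:bifibration}(i) gives weighted twisted complexes over $\B_{n-1}(\A_{h'})$ whose images under $R_k$ are the $U_l$, for every $k$. Let $\U$ be their endomorphism algebra and $\D$ its directed subalgebra. Let $\Q$ be the quotient of the weighted perfect $\D$-modules by $\U$ and its weight shifts. By Proposition \ref{proposition:Lefschetz}, $R_k\Q$ is Morita equivalent to $\W(M_{h_k})$ for every $k\geq0$.

Consider the $i$-th vanishing cycle of $h_k$. After Hurwitz moves independent of $k$, it is the matching cycle of two thimbles. These thimbles are iterated mutations, so they are the images under $R_k$ of two fixed weighted $\D$-modules. The morphisms between the two modules have a homogeneous cohomology basis of two elements. Suppose that their degrees differ by $e\geq0$ and their weights by $v$. Since the $U_l$ are spheres of dimension $n-1+2k$,
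\[
|e-2kv|=n-1+2k\qquad\text{for all }k\geq0.
\]
Hence $e=n-1$ and $v=-1$, and the same element has the lower degree for all $k$. Let $\widetilde{V}_i$ be its cone. By Proposition \ref{proposition:Lefschetz}(iii), $R_k\widetilde{V}_i$ is the $i$-th vanishing cycle of $h_k$, up to shift.
\medskip

\textit{Step 2: determining the weights.} Let $H_{ij}=H^\ast\hom(\widetilde{V}_i,\widetilde{V}_j)$. By Lemma \ref{lemma:TS}, the directed algebra of $h_k$ is $\A_h$ for all $k$. So there are integers $s_i^k$, with $s_i^0=0$ after a choice of shifts, such that
\[
(R_kH_{ij})[s_j^k-s_i^k]\cong e_jH^\ast(\A_h)e_i\qquad(i<j).
\]
The right-hand side does not depend on $k$. Letting $k\rightarrow\infty$, we see that each non-zero $H_{ij}$ with $i<j$ has a single weight $w_{ij}$, and that $2kw_{ij}+s_j^k-s_i^k$ is bounded.

Sum these quantities with signs around a cycle in the graph whose edges are the non-zero $H_{ij}$. The terms $s_i^k$ cancel, so the signed sum of the $w_{ij}$ is zero. We can therefore shift the weights of the $\widetilde{V}_i$ so that all $w_{ij}$ vanish.

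By Poincar\'e duality in $M_{h_k}$, the spaces $R_kH_{ji}$ for $i<j$, and the top classes in $R_kH_{ii}$, now lie in degrees $2k+O(1)$. So they have weight $-1$. Thus a weighted minimal model of the endomorphism algebra of $\bigoplus_i\widetilde{V}_i$ has its directed subalgebra in weight $0$ and everything else in weight $-1$. It is the trivial extension of $\A_h$ by $\V_h/\A_h$. By (\ref{eq:duality}), it is $\B_n(\A_h)$ with its standard weights. This proves (b).
\medskip

\textit{Step 3: the wrapped category.} The $\widetilde{V}_i$ are orthogonal to $\U$. So $\hom(-,\bigoplus_i\widetilde{V}_i)$ is a weighted functor from $\Q^\mathit{op}$ to finite weighted left $\B_n(\A_h)$-modules. By Lemma \ref{lemma:Koszul}(ii), it has the form $G\circ\Phi$. Here $\Phi$ is a weighted functor from $\Q$ to perfect $\Pi_n(\A_h)$-modules, and $\Phi(\widetilde{V}_i)=e_i\A_h$.

Take $k$ large. By Theorem \ref{theorem:double} and Lemma \ref{lemma:Koszul}(iii), taking morphisms to the vanishing cycles is an anti-equivalence from $\W(M_{h_k})$ to the finite left $\V_{h_k}$-modules. This statement does not depend on how $\V_{h_k}$ is identified with $\B_{n+2k}(\A_h)$. The functor in question is $R_kG\circ R_k\Phi$. By Lemma \ref{lemma:Koszul}(iii) again, $R_kG$ extends to an anti-equivalence from $\Pi_{n+2k}(\A_h)^\perf$ onto the same category. Hence $R_k\Phi$ is a Morita equivalence. By Lemma \ref{lemma:Morita}, so is $R_0\Phi$. This proves (c).
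\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:char}(i)]
A simple surface singularity of type $\Gamma$ has a distinguished basis of spheres plumbed along $\Gamma$; see \cite[Section 3]{lu2}. The cohomology of their Fukaya algebra is the zigzag algebra of $\Gamma$, which is the $2$-cyclic completion of its directed part. When $\mathrm{char}(\K)$ is not bad, the zigzag algebra is intrinsically formal \cite[Theorem 1.1]{lw}; see also \cite{etl,lu2}. So (b) holds for the section $h|_{\C^3}$.

The restriction of $h$ to a generic hyperplane containing this $\C^3$ has an isolated critical point. Away from $\C^3$ this is Bertini's theorem, and along $\C^3$ it holds because it holds for $h|_{\C^3}$. Repeating this, we get a flag of subspaces from $\C^3$ to $\C^{n+1}$ on each of which $h$ has an isolated critical point. Applying Proposition \ref{proposition:induction} along the flag gives (b) and (c). Clearly (c) implies (d), and (e) follows by Lemma \ref{lemma:dilation} below.
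\end{proof}

\section{Quasi-dilations}

A Liouville manifold admits a \textit{quasi-dilation} \cite[Lecture 19]{se4} if some class in $\mathit{SH}^1$ is sent by the BV operator to an invertible element of $\mathit{SH}^0$. This property passes to Liouville subdomains by Viterbo functoriality. It also passes from the fiber of a Lefschetz fibration to the total space \cite[Lemma 19.5]{se4}. The next lemma is essentially in \cite{li1,li2}.

\begin{lemma}\label{lemma:dilation}
(d) implies (e).
\end{lemma}
\begin{proof}
By Keller's theorem \cite{ke}, in the form given in its erratum, Connes' operator sends the Casimir class in $\mathit{HH}_{n-1}(\Pi_n(\mathcal{C}))$ to a non-degenerate class in $\mathit{HH}_n(\Pi_n(\mathcal{C}))$. For a Weinstein manifold, the open-closed map is an isomorphism which identifies Connes' operator with the BV operator. It identifies the non-degenerate classes with the invertible elements of $\mathit{SH}^0$ \cite{ga1,ga2,cdgg}.
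\end{proof}

Let $P=\sum x_i^{a_i}$ be a Brieskorn-Pham polynomial. We say that $h$ \textit{lies above} $P$ if, in suitable coordinates, all monomials of $h$ have degree at least $1$ when $x_i$ has degree $1/a_i$.

\begin{lemma}\label{lemma:adjacent}
If $h$ lies above $P$, then $M_P$ embeds in $M_h$ as a Liouville subdomain. The embedding takes any distinguished basis to part of a distinguished basis.
\end{lemma}
\begin{proof}
For small generic $\varepsilon$, the degree $1$ part of $h+\varepsilon P$ has an isolated critical point. Weighted rescaling, which takes ellipsoids to ellipsoids, deforms $h+\varepsilon P$ to this part. That part in turn deforms to $P$ through weighted homogeneous isolated singularities. So the germ of $h+\varepsilon P$ at $0$ has the same Milnor fiber and vanishing cycles as $P$. It occurs in an arbitrarily small deformation of $h$, which gives the embedding \cite[Lemma 9.9]{kea}. A system of vanishing paths for the critical values near $0$ extends to a distinguished system for $h$.
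\end{proof}

Consider the polynomials
\[
P_1=x_0^3+\dots+x_n^3,\qquad P_2=x_0^2+x_1^4+\dots+x_n^4,\qquad P_3=x_0^2+x_1^3+x_2^6+\dots+x_n^6.
\]

\begin{lemma}\label{lemma:normal}
If $h$ is not compound Du Val, it lies above one of $P_1,P_2,P_3$.
\end{lemma}
\begin{proof}
If $h$ has multiplicity at least $3$, it lies above $P_1$. Otherwise $h=x_0^2+g(x_1,\dots,x_n)$. If $g$ has multiplicity at least $4$, then $h$ lies above $P_2$. If $g$ has multiplicity $2$, a generic section has type $A$. If $g$ has multiplicity $3$ and its cubic part is not a cube, a generic section of $g$ by a plane has type $D$.

In the remaining case, versality of the standard unfolding of $x_1^3$ gives coordinates in which
\[
g=x_1^3+a(x_2,\dots,x_n)x_1+b(x_2,\dots,x_n),\qquad\mathrm{ord}\,a\geq3,\quad\mathrm{ord}\,b\geq4.
\]
Restricting $(x_2,\dots,x_n)$ to a generic line gives $E_6$, $E_7$ or $E_8$, unless $\mathrm{ord}\,a\geq4$ and $\mathrm{ord}\,b\geq6$. In that case $h$ lies above $P_3$.
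\end{proof}

\begin{proposition}\label{proposition:none}
If $n\geq3$ and $h$ lies above one of $P_1,P_2,P_3$, then $M_h$ has no quasi-dilation over any field.
\end{proposition}
\begin{proof}
By Lemma \ref{lemma:adjacent} we may assume that $h=P_i$. The Milnor fiber of $P_i$ in dimension $n+1$ has a Lefschetz fibration whose fiber is the Milnor fiber of $P_i$ in dimension $n$. So we may also assume that $n\geq4$.

The polynomials $P_1,P_2,P_3$ are homogeneous of degrees $3,4,6$ for the weights
\[
(1,\dots,1),\qquad(2,1,\dots,1),\qquad(3,2,1,\dots,1).
\]
In each case the circle action on the link $Y$ is free and is a Reeb flow. In each case the sum of the weights minus the degree is $n-2$. The Morse-Bott spectral sequence for $\mathit{SH}^\ast(M_h)$ (see \cite{kvk} and \cite[Example 2.7]{se3}) therefore starts from
\[
H^\ast(M_h)\oplus\bigoplus_{j\geq1}H^\ast(Y)[2j(n-2)].
\]
The link is $(n-2)$-connected, so its cohomology lies in degrees $0,n-1,n,2n-1$. The summand with $j=1$ then lies in degrees $4-2n$, $3-n$, $4-n$ and $3$. Those with $j\geq2$ lie in degrees at most $7-2n$. Since $n\geq4$ and $H^1(M_h)=0$, we get $\mathit{SH}^1(M_h)=0$. But $\mathit{SH}^\ast(M_h)\neq0$, because $M_h$ contains a Lagrangian sphere. So there is no quasi-dilation.
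\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:char}(ii)]
We have (c)$\Rightarrow$(d)$\Rightarrow$(e). Lemma \ref{lemma:normal} and Proposition \ref{proposition:none} give (e)$\Rightarrow$(a).

Suppose that (b) holds and $h$ is not compound Du Val. By Proposition \ref{proposition:induction}, $h+z^6$ satisfies (c), hence (e). But $h+z^6$ lies above one of the $P_i$ in one more variable. This contradicts Proposition \ref{proposition:none}.
\end{proof}

\section{Characteristic two}\label{section:two}

\begin{proposition}\label{proposition:two}
Let $\mathrm{char}(\K)=2$ and $n\geq2$. Then (b) fails for $P=x_0^2+x_1^3+\dots+x_n^3$, with the basis of Lemma \ref{lemma:TS}.
\end{proposition}
\begin{proof}
All our algebras are defined over $\mathbb{F}_2$. We compute there and extend scalars at the end.

We begin with the pair $(\A_3,\V_3)$, replaced by its cohomology. Let $\beta\in\V_3$ be the matrix unit opposite to $\alpha$, so that $\alpha\beta\alpha=\alpha$. A bimodule retraction $\V_3\rightarrow\A_3$ would kill $\beta$, because $\A_3$ has no morphism in that direction. It would then kill $\alpha$, which is absurd. Hence $t_3\neq0$.

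The bimodule $\V_3/\A_3=\J_3[1]$ has a projective resolution with one generator $\beta$ and one relation $\alpha\beta\alpha$. Mapping this resolution to $\A_3$ gives the complex $0\rightarrow\mathbb{F}_2\alpha$. So the cohomology of the complex of bimodule maps $\J_3\rightarrow\A_3$ is one-dimensional, spanned by $t_3$.

Now let $\A,\V,\J,t$ be the data for $x_1^3+\dots+x_n^3$. By Lemma \ref{lemma:TS},
\[
\A=\A_3^{\otimes n},\qquad\J=\J_3^{\otimes n},\qquad t=t_3^{\otimes n}.
\]
By the K\"unneth formula, $t$ is non-zero and spans the bimodule maps $\J\rightarrow\A$ in the derived category. Since $\J$ is invertible, $t\otimes1$ and $1\otimes t$ are non-zero elements of the one-dimensional $\mathbb{F}_2$-vector space of maps $\J\otimes_\A\J\rightarrow\J$. So they are equal.

Extend scalars to $\K$. By (S1), $\V_P=\V^\sigma=\A\oplus\J$, and the product on $\J$ is $1\otimes t$. Every bimodule section of $\V_P\rightarrow\V_P/\A=\J$ has the form $(ct,\id)$ with $c\in\K$. Applying this section to both factors, multiplying, and projecting to $\V_P/\A$ gives the map
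\[
1\otimes t+c\,(t\otimes1+1\otimes t)=1\otimes t\neq0.
\]
In a cyclic completion there is a section for which this map vanishes. A quasi-isomorphism over $\Bbbk$ preserves directed subalgebras, so it would carry that section to one for $\V_P$. Hence $\V_P$ is not a cyclic completion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:char}(iii)]
If the Hessian has rank at least $2$, then $h$ has a section of type $A$, and (b) and (c) hold by part (i).

Conversely, since (c) implies (b), suppose that (b) holds and that the Hessian has rank at most $1$. By Proposition \ref{proposition:induction}, $h+z^3$ satisfies (b) for every distinguished basis. It lies above $P=x_0^2+x_1^3+\dots+x_n^3+z^3$. By Lemma \ref{lemma:adjacent}, $\V_P$ is therefore the full subalgebra of a cyclic completion on a subset of the objects. So $\V_P$ is itself a cyclic completion, which contradicts Proposition \ref{proposition:two}.
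\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{as} M. Abouzaid and P. Seidel, \textit{Lefschetz fibration methods in wrapped Floer cohomology}, unpublished manuscript.
\bibitem{cdgg} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \textit{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv:1712.09126.
\bibitem{ekl} T. Ekholm and Y. Lekili, \textit{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).
\bibitem{etl} T. Etg\"u and Y. Lekili, \textit{Koszul duality patterns in Floer theory}, Geom. Topol. 21 (2017).
\bibitem{evl} J. D. Evans and Y. Lekili, \textit{Symplectic cohomology of compound Du Val singularities}, arXiv:2104.11713.
\bibitem{fu} M. Futaki and K. Ueda, \textit{Homological mirror symmetry for Brieskorn-Pham singularities}, Selecta Math. 17 (2011).
\bibitem{gam} B. Gammage, \textit{Mirror symmetry for Berglund-H\"ubsch Milnor fibers}, arXiv:2010.15570.
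\bibitem{ga1} S. Ganatra, \textit{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.
\bibitem{ga2} S. Ganatra, \textit{Cyclic homology, $S^1$-equivariant Floer cohomology and Calabi-Yau structures}, Geom. Topol. 27 (2023).
\bibitem{gps} S. Ganatra, J. Pardon and V. Shende, \textit{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
\bibitem{iq} A. Ikeda and Y. Qiu, \textit{$q$-Stability conditions on Calabi-Yau-$\mathbb{X}$ categories}, Compos. Math. 159 (2023).
\bibitem{kl} D. Karabas and S. Lee, \textit{The wrapped Fukaya category of plumbings}, arXiv:2405.10783.
\bibitem{kea} A. Keating, \textit{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. 7 (2014).
\bibitem{ke} B. Keller, \textit{Deformed Calabi-Yau completions}, J. Reine Angew. Math. 654 (2011); erratum, arXiv:1809.01126.
\bibitem{kvk} M. Kwon and O. van Koert, \textit{Brieskorn manifolds in contact topology}, Bull. Lond. Math. Soc. 48 (2016).
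\bibitem{lu1} Y. Lekili and K. Ueda, \textit{Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures}, arXiv:1806.04345.
\bibitem{lu2} Y. Lekili and K. Ueda, \textit{Homological mirror symmetry for Milnor fibers of simple singularities}, arXiv:2004.07374.
\bibitem{li1} Y. Li, \textit{Koszul duality via suspending Lefschetz fibrations}, J. Topol. 12 (2019), 1174--1245.
\bibitem{li2} Y. Li, \textit{Exact Calabi-Yau categories and odd-dimensional Lagrangian spheres}, arXiv:1907.09257.
\bibitem{li3} Y. Li, \textit{Nonexistence of exact Lagrangian tori in affine conic bundles over $\C^n$}, arXiv:2104.10050.
\bibitem{lw} J. Liu and Z. Wang, \textit{$A_\infty$-deformations of zigzag algebras via Ginzburg dg algebras}, arXiv:2301.06757.
\bibitem{re} M. Reid, \textit{Minimal models of canonical 3-folds}, Adv. Stud. Pure Math. 1 (1983).
\bibitem{seg} E. Segal, \textit{The $A_\infty$ deformation theory of a point and the derived categories of local Calabi-Yaus}, J. Algebra 320 (2008).
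\bibitem{se1} P. Seidel, \textit{Fukaya categories and Picard-Lefschetz theory}, European Mathematical Society, 2008.
\bibitem{se2} P. Seidel, \textit{Suspending Lefschetz fibrations, with an application to local mirror symmetry}, Comm. Math. Phys. 297 (2010).
\bibitem{se3} P. Seidel, \textit{Disjoinable Lagrangian spheres and dilations}, Invent. Math. 197 (2014).
\bibitem{se4} P. Seidel, \textit{Lectures on categorical dynamics and symplectic topology}, lecture notes, 2013.
\bibitem{ss} P. Seidel and J. Solomon, \textit{Symplectic cohomology and $q$-intersection numbers}, Geom. Funct. Anal. 22 (2012).
\end{thebibliography}

\end{document}
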